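# A Multiple-Stage Testing Approach to Learning Ferromagnetic Ising Models at Every Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the estimation of a ferromagnetic Ising model on $p$ spins when the graph is unknown and the couplings may be arbitrarily large. We analyze a stepwise procedure that tests the $M$ candidate interactions individually and adjusts one coupling per stage. From $n$ observations it returns a ferromagnetic model whose excess Kullback–Leibler risk is at most $12p\sqrt{\log(2M/\delta)/n}$ with probability $1-\delta$. No condition is placed on the degrees, the temperature, or the distribution of the data. For pairwise models the procedure runs in polynomial time, and its rate $p\sqrt{\log p/n}$ is minimax optimal when $\log p\le n\le p^{2-\gamma}$. With interactions of all orders, the minimax rate is $p^{3/2}/\sqrt n$ when $p\le n\le 2^{p/8}$, although there are $2^p-1$ parameters. The proofs rest on a sum rule for ferromagnets that resembles Foster's theorem for electrical networks.

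**Keywords:** Ising model, total positivity, multiple testing, stepwise selection, high dimensionality, minimax rate.

***JEL classification:*** C12, C13, C52, C55.

## 1 Introduction

The Ising model is the standard description of dependence among many binary variables, and its estimation in high dimensions has been studied extensively. Important contributions include Ravikumar et al. (2010), Bresler (2015), Vuffray et al. (2016), and Klivans and Meka (2017). These authors recover the graph from a number of observations that is logarithmic in the number $p$ of spins. Their bounds deteriorate with the *width*, the largest total coupling at a single spin. Santhanam and Wainwright (2012) show that an exponential dependence on the width is unavoidable for graph recovery.

This obstacle does not apply when the target is the distribution itself. Devroye et al. (2020) show that $O(p^2/\varepsilon^2)$ observations give total variation error $\varepsilon$ whatever the couplings, but their estimator is not computationally efficient. For trees, Daskalakis and Pan (2021) and Bhattacharyya et al. (2021) obtain efficient and nearly optimal estimators with no condition on the couplings. For graphs with cycles, the guarantees of Gaitonde and Mossel (2024) and Daskalakis et al. (2025) still restrict the interaction matrix.

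In this paper we consider *ferromagnetic* models, in which all couplings are nonnegative. Lauritzen et al. (2021) study the existence and computation of their maximum likelihood estimator (MLE). In the Gaussian counterpart, Soloff et al. (2020) prove that the sign restriction alone gives a Kullback–Leibler (KL) error of order $p\sqrt{\log p/n}$. To our knowledge it has remained open whether the same holds for binary variables, and at what rate such models can be learned when nothing but the signs is assumed.

Our contributions are threefold. First, we prove an inequality that limits the total coupling of any ferromagnet (Proposition 2.1). Second, we deduce that a stepwise testing procedure has excess KL risk $O(p\sqrt{\log p/n})$ over pairwise ferromagnets and runs in polynomial time (Theorem 3.1). Thus $O(\varepsilon^{-2}\log p)$ observations give error $\varepsilon$ per spin on every graph and at every temperature. With a smaller threshold, the procedure attains the total variation rate of Devroye et al. (2020) up to a logarithmic factor (Theorem 3.2). Third, we allow interactions of any order and prove matching lower bounds (Theorem 3.3). We also obtain a risk bound for the unpenalized MLE (Theorem 3.4).

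The closest earlier method is the regularized maximum entropy estimator of Dudík et al. (2007). Our procedure is a variant of their coordinate updates and of the feature induction of Della Pietra et al. (1997). The risk bound of Dudík et al. (2007) is proportional to a weighted $\ell_1$ norm of the couplings. The new point is that for ferromagnets this norm can be replaced by a constant multiple of $p$. For computation we use the algorithm of Jerrum and Sinclair (1993); the link between approximate counting and maximum entropy is developed by Singh and Vishnoi (2014).

Three limitations should be noted. The procedure does not recover the graph. Its running time is shown to be polynomial only for pairwise models. Finally, we do not prove a faster rate when the unknown graph is sparse.

The rest of the paper is organized as follows. Section 2 introduces the model, the sum rule and the test statistic. Section 3 presents the procedure and its properties. Section 4 concludes. Appendix A contains the technical lemmas, and Appendix B proves the main results.

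*Notation.* Logarithms are natural. We write $H$ for Shannon entropy, $\mathrm{KL}(P\|Q)$ for the KL divergence, and $\mathrm{TV}(P,Q)$ for the total variation distance. Powers of vectors and inequalities between vectors are coordinatewise, and a scalar added to a vector is added to each coordinate. The letter $C$ denotes a positive absolute constant whose value may change between occurrences.

## 2 The Model and the Test Statistic

In this section we define the model and state the sum rule. We then show that any model that passes a simple family of tests is a good estimator.

### 2.1 The Model

Let $\mathcal E$ be a family of $M\ge2$ nonempty subsets of $\{1,\dots,p\}$, called the *candidate interactions*. For $x\in\{-1,1\}^p$ and a subset $e$, put
$$
\chi_e(x)=\prod_{i\in e}x_i,\qquad d_e(x)=\mathbf 1\{\chi_e(x)=-1\}.
$$
We say that $x$ *violates* $e$ when $d_e(x)=1$. A vector of couplings $w\in[0,\infty)^{\mathcal E}$ defines the ferromagnet
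$$
P_w(x)=\frac{1}{Z(w)}\exp\Big(-\sum_{e\in\mathcal E}w_ed_e(x)\Big). \tag{2.1}
$$
Equivalently, $P_w(x)\propto\exp(\sum_eJ_e\chi_e(x))$ with $J_e=w_e/2$. The all-plus configuration violates nothing, so $1\le Z(w)\le2^p$.

We call the model *pairwise* if every $e\in\mathcal E$ has at most two elements. Taking all singletons and pairs gives the usual ferromagnetic Ising model with an unknown graph and nonnegative external fields.

For any distribution $P$ on $\{-1,1\}^p$, let $\pi_e(P)=E_Pd_e$, and write $\pi_e(w)=\pi_e(P_w)$. The function $\log Z$ is convex with gradient $-\pi(w)$, and
$$
\mathrm{KL}(P\|P_w)=\langle w,\pi(P)\rangle+\log Z(w)-H(P). \tag{2.2}
$$

### 2.2 Strong Couplings and Rare Violations

The sum $\sum_ew_e$ can be arbitrarily large. The next result shows that little of it can sit on interactions that are violated with appreciable probability. Let
$$
\phi(y)=\int_0^1y^s\,ds,
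$$
so that $\phi(y)=(1-y)/\log(1/y)$ for $0<y<1$.

**Proposition 2.1.** *For every family $\mathcal E$ and every $w\ge0$,*
$$
\sum_{e\in\mathcal E}w_e\,\phi\big(2\pi_e(w)\big)\le2p.
$$
*In particular,*
$$
\sum_{e\in\mathcal E}w_e\sqrt{\pi_e(w)}\le\sqrt2\,p. \tag{2.3}
$$

The order $p$ cannot be improved. For independent spins with $w_{\{i\}}=2$, the left side of (2.3) is about $0.69p$.

Proposition 2.1 plays the role of Foster's (1949) identity, by which conductance times effective resistance sums to $p-1$ over a connected network. Related bounds drive the sparsification of cuts and codes in Benczúr and Karger (2015) and Khanna et al. (2024). Our proof counts rank increments in a random subset of $\mathcal E$, as in the sampling lemma of Karger et al. (1995).

### 2.3 The Test Statistic

Given observations $X_1,\dots,X_n$, let $\hat\pi_e=n^{-1}\sum_{i}d_e(X_i)$. We compare a candidate model with the data through the residuals
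$$
r_e(w)=\sqrt{\pi_e(w)}-\sqrt{\hat\pi_e},\qquad e\in\mathcal E.
$$
The square root stabilizes the binomial variance, so one threshold serves all interactions. A large positive residual means that the model violates $e$ more often than the data do.

Fix a threshold $c\in(0,1]$. We call $w\ge0$ *$c$-balanced* if
$$
r_e(w)\le3c\ \text{ for all }e,\qquad r_e(w)\ge c\ \text{ for all }e\text{ with }w_e>0. \tag{2.4}
$$
The first condition says that no interaction calls for a stronger coupling. The second leaves a margin against overfitting on every interaction in use.

### 2.4 Basic Assumptions

**Assumption 1.** $X_1,\dots,X_n$ are independent draws from a distribution $P$ on $\{-1,1\}^p$.

**Assumption 2.** Whenever the procedure requests $r_e(w)$, it receives a number $\tilde r_e$ with $|\tilde r_e-r_e(w)|\le c/4$.

**Assumption 3.** $P=P_{w^*}$ for some $w^*\in[0,\infty)^{\mathcal E}$.

Assumption 1 allows the model to be misspecified. Assumption 2 concerns computation only. It can always be met by summing over all configurations, and Proposition 3.1 shows how to meet it in polynomial time for pairwise models. Among the upper bounds, only Theorem 3.2 needs Assumption 3.

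### 2.5 The Properties of Balanced Models

The following result is deterministic.

**Proposition 2.2.** *Let $w$ be $c$-balanced, and let $Q$ be any distribution with*
$$
\max_{e\in\mathcal E}\big|\sqrt{\pi_e(Q)}-\sqrt{\hat\pi_e}\big|\le c. \tag{2.5}
$$
*Then*
$$
\mathrm{KL}(Q\|P_w)\le\inf_{v\ge0}\mathrm{KL}(Q\|P_v)+12pc.
$$

It therefore suffices to find a balanced model, which is the task of the next section.

## 3 The Multiple-Stage Procedure

Changing one coupling alters the other residuals. The tests must therefore be repeated, and a coupling introduced early may have to be reduced later.

### 3.1 The Procedure

Start from $w=0$, and put $\eta=c/4$ and $K=\lfloor3p/c^3\rfloor$. Each stage consists of the following steps.

1. Obtain $\tilde r_e$ at the current $w$ for every $e\in\mathcal E$.
2. If some $e$ has $\tilde r_e>11c/4$, increase one such $w_e$ by $\eta$ and go to the next stage.
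3. Otherwise, if some $e$ with $w_e>0$ has $\tilde r_e<5c/4$, decrease one such $w_e$ by $\eta$ and go to the next stage.
4. Otherwise, stop.

The procedure is halted after $K+1$ stages in any case. We denote its output by $\hat w$. All couplings remain nonnegative multiples of $\eta$.

**Proposition 3.1.** *(i) Under Assumption 2, the procedure reaches Step 4 after at most $K$ updates, and $\hat w$ is $c$-balanced.*

*(ii) For pairwise models and $\delta\in(0,1)$, there is a randomized implementation that runs in time polynomial in $n$, $p$, $1/c$ and $\log(1/\delta)$, and for which Assumption 2 holds with probability at least $1-\delta$.*

When this implementation is used, its failure probability is added to those stated below.

### 3.2 The Kullback–Leibler Risk

We can now state the main result.

**Theorem 3.1.** *Suppose that Assumptions 1 and 2 hold. Let $\delta\in(0,1)$ and $n\ge\log(2M/\delta)$, and set $c=\sqrt{\log(2M/\delta)/n}$. With probability at least $1-\delta$,*
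$$
\mathrm{KL}(P\|P_{\hat w})\le\inf_{v\ge0}\mathrm{KL}(P\|P_v)+12p\sqrt{\frac{\log(2M/\delta)}{n}}.
$$

For pairwise models, $M\le p(p+1)/2$. The excess risk per spin then vanishes as soon as $n/\log p\to\infty$.

If $\mathcal E$ contains all nonempty subsets, then $\log M\le p$. By Pinsker's inequality, every ferromagnet of arbitrary order can thus be learned to total variation error $\varepsilon$ from $O(p^3/\varepsilon^4)$ observations, at any fixed confidence level.

### 3.3 Total Variation in Large Samples

When $n$ exceeds $M$, a smaller threshold gives a parametric rate.

**Theorem 3.2.** *Suppose that Assumptions 1–3 hold, and set $c=1/(6np)$. With probability at least $1-\delta$,*
$$
\mathrm{TV}(P,P_{\hat w})\le C\sqrt{\frac{M\log(2np)+\log(1/\delta)}{n}}.
$$

Hence pairwise ferromagnets on an unknown graph are learned in polynomial time from $O(p^2\varepsilon^{-2}\log(p/\varepsilon))$ observations. If the graph is known, $p^2$ can be replaced by the number of its vertices and edges.

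### 3.4 Optimality

Define the minimax risk
$$
R_n(\mathcal E)=\inf_{\hat Q}\ \sup_{w\ge0}\ E_w\,\mathrm{KL}(P_w\|\hat Q).
$$
The infimum is over all estimators based on $n$ observations. They need not be efficient, and they need not return a ferromagnet.

**Theorem 3.3.** *(i) For every $\mathcal E$ and $n$, we have $R_n(\mathcal E)\le15p\sqrt{\log(2Mn)/n}$.*

*(ii) If $\mathcal E$ contains all pairs, $p\ge8$ and $\log p\le n\le p^2$, then*
$$
R_n(\mathcal E)\ge\frac pC\sqrt{\frac{1+\log(p^2/n)}{n}}.
$$

*(iii) If $\mathcal E$ contains all nonempty subsets, $p\ge8$ and $p\le n\le2^{p/8}$, then*
$$
R_n(\mathcal E)\ge\frac{p^{3/2}}{C\sqrt n}.
$$

For fixed $\gamma>0$ and $\log p\le n\le p^{2-\gamma}$, parts (i) and (ii) show that the pairwise minimax rate is exactly $p\sqrt{\log p/n}$. The models used for (ii) have bounded width, so allowing arbitrarily strong couplings costs only a constant factor. Parts (i) and (iii) give the exact rate $p^{3/2}/\sqrt n$ for ferromagnets of arbitrary order.

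### 3.5 The Unpenalized Estimator

The sum rule also controls the MLE, which has no tuning parameter. When every $\hat\pi_e$ is positive, the function $\langle w,\hat\pi\rangle+\log Z(w)$ attains its minimum over $w\ge0$. We denote the minimizer by $\check w$.

**Theorem 3.4.** *Suppose that Assumption 1 holds, and put $\ell=\log(2M/\delta)$. With probability at least $1-\delta$, either some $\hat\pi_e$ is zero or*
$$
\mathrm{KL}(P\|P_{\check w})\le\inf_{v\ge0}\mathrm{KL}(P\|P_v)+\frac{\sqrt2\,p\,(4\sqrt\ell+\ell)}{\sqrt n}.
$$

## 4 Conclusion

Nonnegativity of the couplings is enough to learn an Ising model, with small error per spin, from logarithmically many observations. A stepwise procedure based on individual tests attains the minimax rate at every temperature, and it runs in polynomial time for pairwise models. We leave open whether a polynomial-time method can learn a ferromagnet with $m$ unknown edges and unrestricted couplings, in total variation, from a sample nearly linear in $m+p$.

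# Appendix

Appendix A collects six lemmas. Appendix B proves the propositions and theorems in the order in which they were stated.

## A Technical Lemmas

We identify subsets of $\{1,\dots,p\}$ with vectors in $\mathbb F_2^p$. For $A\subseteq\mathcal E$, we write $\operatorname{span}A$ and $\operatorname{rk}A$ for its span and rank. For a nonempty subset $S$, let $\rho_S=E_{P_w}\chi_S$, so that $\rho_e=1-2\pi_e(w)$.

The first lemma is the random-cluster representation of Fortuin and Kasteleyn (1972) and Edwards and Sokal (1988), with the usual comparison to independent percolation. We include the proof to cover interactions of any order.

**Lemma A.1.** *Let $A^-$ and $A^+$ be random subsets of $\mathcal E$ that contain each $e$ independently, with probabilities $\tanh(w_e/2)$ and $1-e^{-w_e}$ respectively. For every $S$,*
$$
\Pr(S\in\operatorname{span}A^-)\le\rho_S\le\Pr(S\in\operatorname{span}A^+).
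$$
*In particular, $\rho_e\ge\tanh(w_e/2)$.*

**Proof.** Put $\beta_e=1-e^{-w_e}$. Give the pair $(x,A)$ a probability proportional to
$$
\prod_{e\in A}\beta_e\mathbf 1\{d_e(x)=0\}\prod_{e\notin A}(1-\beta_e).
$$
Summing over $A$ shows that $x$ has law $P_w$. Given $A$, the vector $x$ is uniform on the subgroup where $\chi_e=1$ for all $e\in A$. Hence $\rho_S=\Pr(S\in\operatorname{span}A)$.

This subgroup has $2^{p-\operatorname{rk}A}$ elements. Given the status of all other interactions, the probability that $e\in A$ is therefore either $\beta_e$ or $\beta_e/(2-\beta_e)=\tanh(w_e/2)$. By averaging, it lies between these values given the status of any set of other interactions. Revealing the interactions in turn, with common uniform variables, yields a coupling with $A^-\subseteq A\subseteq A^+$. ∎

The next inequality comes from reliability theory; see Birnbaum et al. (1966).

**Lemma A.2.** *Let $\mathcal D$ be a family of subsets of a finite set, closed under taking subsets. Let $h(z)$ be the probability that a random set, which omits each element $e$ independently with probability $z_e$, belongs to $\mathcal D$. Then $h(z^s)\ge h(z)^s$ for $0<s\le1$.*

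**Proof.** We use induction on the number of elements. With no elements, $h\in\{0,1\}$. Otherwise fix $e$ and write $h(z)=z_eh_0+(1-z_e)h_1$, where $h_0\ge h_1$ are the conditional probabilities when $e$ is omitted and included. The induction hypothesis gives
$$
h(z^s)\ge h_1^s+(z_eh_0)^s-(z_eh_1)^s.
$$
The increments of the concave function $y\mapsto y^s$ are nonincreasing, and $z_eh_1\le h_1$. The right side is therefore at least $\big(h_1+z_e(h_0-h_1)\big)^s=h(z)^s$. ∎

For $u\in[0,\infty)^{\mathcal E}$, define
$$
G(u)=\inf_{w\ge0}\big\{\langle w,u\rangle+\log Z(w)\big\}.
$$
This function is nondecreasing in each coordinate. By convexity, a vector $w\ge0$ attains the infimum if and only if
$$
\pi_e(w)\le u_e\ \text{ for all }e,\quad\text{with equality whenever }w_e>0. \tag{A.1}
$$
By (2.2), every distribution $Q$ satisfies
$$
\inf_{v\ge0}\mathrm{KL}(Q\|P_v)=G(\pi(Q))-H(Q). \tag{A.2}
$$
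The next lemma uses Proposition 2.1, whose proof needs only Lemmas A.1 and A.2.

**Lemma A.3.** *For $a\in[0,\infty)^{\mathcal E}$ and $t>0$,*
$$
G\big((a+t)^2\big)\le G(a^2)+2\sqrt2\,pt.
$$

**Proof.** Let $g(s)=G((a+s)^2)$. For $s>0$ the infimum is attained at some $w$, because $\log Z\ge0$ and the linear term is coercive. By (A.1) and (2.3),
$$
\sum_ew_e(a_e+s)\le\sqrt2\,p,\qquad\text{and hence}\qquad\sum_ew_e\le\sqrt2\,p/s.
$$
Using the same $w$ at $s+\tau$, for $\tau>0$, gives
$$
g(s+\tau)\le g(s)+2\sqrt2\,p\tau+\sqrt2\,p\tau^2/s.
$$
Fix $s_0\in(0,t)$, sum this inequality over a partition of $[s_0,t]$, and let the mesh tend to zero. We obtain $g(t)\le g(s_0)+2\sqrt2\,pt$. Finally, $g$ is an infimum of continuous functions, so $\limsup_{s_0\downarrow0}g(s_0)\le g(0)$. ∎

**Lemma A.4.** *Under Assumption 1, condition (2.5) holds for $Q=P$ with probability at least $1-2Me^{-nc^2}$.*

**Proof.** By the Chernoff bound, the probability that $\hat\pi_e$ falls at or beyond $y$, on either side of $\pi_e(P)$, is at most $\exp\{-n\,\mathrm{kl}(y,\pi_e(P))\}$. Here $\mathrm{kl}$ is the KL divergence between Bernoulli laws. It dominates the squared Hellinger distance, so $\mathrm{kl}(y,\pi)\ge(\sqrt y-\sqrt\pi)^2$. A union bound over both tails and all $e$ completes the proof. ∎

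**Lemma A.5** (Jerrum and Sinclair, 1993). *There is a randomized algorithm that, given nonnegative numbers $(J_{ij})_{i<j\le m}$ and $\varepsilon\in(0,1)$, approximates*
$$
\sum_{x\in\{-1,1\}^m}\exp\Big(\sum_{i<j}J_{ij}x_ix_j\Big)
$$
*within relative error $\varepsilon$ with probability at least $3/4$. It uses a number of arithmetic operations polynomial in $m$ and $1/\varepsilon$.*

The last lemma is a standard link between predictive risk and mutual information; see Haussler and Opper (1997).

**Lemma A.6.** *Let $W\ge0$ be a random coupling vector with finitely many values. Given $W$, let $X_1,X_2,\dots$ be independent with law $P_W$, and let $\rho_e$ be computed under $P_W$. Put $I_m=I(W;X_1,\dots,X_m)$. Then*
$$
I_n\le\frac n2\,E\sum_eW_e\rho_e,\qquad R_n(\mathcal E)\ge\frac{I_N-I_n}{N}\quad\text{for all }N\ge1.
$$

**Proof.** Let $U$ be the uniform distribution. We have $I_n\le nE\,\mathrm{KL}(P_W\|U)$, and
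$$
\mathrm{KL}(P_w\|U)+\mathrm{KL}(U\|P_w)=\sum_ew_e\big(\tfrac12-\pi_e(w)\big)=\tfrac12\sum_ew_e\rho_e.
$$
This proves the first claim.

The second claim is trivial for $N\le n$, so let $N>n$. The Bayes predictive distribution minimizes expected logarithmic loss. Every estimator therefore satisfies
$$
E\,\mathrm{KL}(P_W\|\hat Q)\ge H(X_{n+1}\mid X_1,\dots,X_n)-H(X_1\mid W)=I_{n+1}-I_n.
$$
By exchangeability, $H(X_{m+1}\mid X_1,\dots,X_m)$ is nonincreasing in $m$. Hence $I_N-I_n\le N(I_{n+1}-I_n)$. ∎

## B Proofs of the Main Results

**Proof of Proposition 2.1.** Give each $e\in\mathcal E$ an independent exponential clock of rate $w_e/2$. Let $A_s$ be the set of interactions whose clocks have rung by time $s$, and put
$$
q_e(s)=\Pr(e\notin\operatorname{span}A_s).
$$
The rank of $A_s$ increases by one exactly when the clock of an interaction outside the current span rings. Such a clock cannot have rung before, so
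$$
\frac{d}{ds}E\operatorname{rk}A_s=\sum_e\frac{w_e}{2}\,q_e(s).
$$
The rank never exceeds $p$, and integration gives
$$
\sum_ew_e\int_0^1q_e(s)\,ds\le2p. \tag{B.1}
$$

For $y\ge0$ we have $1-\tanh y=2/(e^{2y}+1)\le e^{-y}$. Thus $A_1$ is stochastically smaller than $A^-$, and Lemma A.1 gives
$$
q_e(1)\ge1-\rho_e=2\pi_e(w).
$$
The family of sets whose span misses $e$ is closed under taking subsets. Moreover, $A_s$ omits each $f\in\mathcal E$ with probability $(e^{-w_f/2})^s$. Lemma A.2 therefore yields
$$
q_e(s)\ge q_e(1)^s\ge(2\pi_e(w))^s,\qquad0<s\le1.
$$
Substituting in (B.1) proves the first claim. Jensen's inequality gives $\phi(y)\ge\sqrt y$, which proves (2.3). ∎

**Proof of Proposition 2.2.** Put $u_e=\max\{\pi_e(w),\pi_e(Q)\}$. If $w_e>0$, then (2.4) and (2.5) give
$$
\sqrt{\pi_e(w)}\ge\sqrt{\hat\pi_e}+c\ge\sqrt{\pi_e(Q)},
$$
so $u_e=\pi_e(w)$. Thus (A.1) holds, and $w$ attains $G(u)$. For every $e$, the same two conditions give $\sqrt{u_e}\le\sqrt{\pi_e(Q)}+4c$.

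By (2.2), the monotonicity of $G$ and Lemma A.3,
$$
\begin{aligned}
\mathrm{KL}(Q\|P_w)+H(Q)&\le\langle w,u\rangle+\log Z(w)=G(u)\\
&\le G\big((\sqrt{\pi(Q)}+4c)^2\big)\le G(\pi(Q))+8\sqrt2\,pc.
\end{aligned}
$$
The result follows from (A.2), since $8\sqrt2<12$. ∎

**Proof of Proposition 3.1.** (i) Let $u_e=(\sqrt{\hat\pi_e}+2c)^2$ and $F(w)=\langle w,u\rangle+\log Z(w)$. Then $F\ge0$ on the nonnegative orthant, and $F(0)=p\log2$.

Consider an update of $w_e$, and write $\pi=\pi_e(w)$ for the value before the update. Changing $w_e$ by $t$ changes $F$ by
$$
tu_e+\log\big(1+\pi(e^{-t}-1)\big)\le t(u_e-\pi)+\pi t^2,\qquad|t|\le1.
$$
In Step 2, Assumption 2 gives $r_e(w)>5c/2$, so $\sqrt\pi>\sqrt{u_e}+c/2$, and $t=\eta$. In Step 3, it gives $r_e(w)<3c/2$, so $\sqrt\pi<\sqrt{u_e}-c/2$, and $t=-\eta$. In both cases $t(u_e-\pi)=-\eta|u_e-\pi|$, and
$$
|u_e-\pi|\ge\frac c2\big(\sqrt\pi+\sqrt{u_e}\big)\ge\eta\pi+c^2.
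$$
Every update therefore decreases $F$ by at least $\eta c^2=c^3/4$. The number of updates is at most $4p\log2/c^3$, and hence at most $K$. When Step 4 is reached, Assumption 2 turns the stopping conditions into (2.4).

(ii) Introduce an extra spin $x_0$ and replace each singleton term $x_i$ by $x_0x_i$. Then $2\exp(\sum_ew_e/2)Z(w)$ is a sum of the form in Lemma A.5. If $\mathbf 1_e$ denotes the unit vector at $e$, then
$$
\pi_e(w)=\frac{1-Z(w+\mathbf 1_e)/Z(w)}{1-\exp(-1)}.
$$
Approximate both partition functions within relative error $c^2/100$, and replace a negative result by zero. This gives $\pi_e(w)$ within additive error $c^2/16$, and hence its square root within $c/4$.

There are at most $2M(K+1)$ such approximations, and all couplings involved are bounded by $(K+1)\eta+1$. Taking the median of $O(\log(2M(K+1)/\delta))$ independent runs for each one makes all of them accurate with probability at least $1-\delta$. ∎

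**Proof of Theorem 3.1.** By Lemma A.4, condition (2.5) holds for $Q=P$ with probability at least $1-\delta$. By Proposition 3.1, $\hat w$ is $c$-balanced. Proposition 2.2 gives the result. ∎

**Proof of Theorem 3.2.** The empirical distribution satisfies (2.5) for every $c$. Apply Proposition 2.2 to it, and compare with $v=w^*$. Since $12pc=2/n$, we obtain
$$
\prod_{i=1}^n\frac{P_{\hat w}(X_i)}{P(X_i)}\ge\exp(-2).
$$
For a fixed distribution $Q$, Markov's inequality applied to the square root of the likelihood ratio gives
$$
\Pr\Big(\prod_{i=1}^n\frac{Q(X_i)}{P(X_i)}\ge\exp(-2)\Big)\le\exp(1)\Big(\sum_x\sqrt{P(x)Q(x)}\Big)^n\le\exp\Big(1-\frac n2\mathrm{TV}(P,Q)^2\Big).
$$
The last step uses $\sum_x\sqrt{P(x)Q(x)}\le\sqrt{1-\mathrm{TV}(P,Q)^2}$.

The output $\hat w$ belongs to the fixed grid $\{0,\eta,\dots,K\eta\}^{\mathcal E}$, with $K=648n^3p^4$. A union bound over this grid shows that, with probability at least $1-\delta$,
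$$
\mathrm{TV}(P,P_{\hat w})^2\le\frac2n\big(1+M\log(K+1)+\log(1/\delta)\big).\qquad∎
$$

**Proof of Theorem 3.3.** (i) Let $c=\sqrt{\log(2Mn)/n}$. If $c>1$, the uniform distribution has risk at most $p\log2\le pc$. Otherwise, run the procedure with exact residuals. By Theorem 3.1, the loss is at most $12pc$ outside an event of probability $1/n\le c^2$.

A balanced model has $\sqrt{\pi_e(\hat w)}\ge c$ whenever $\hat w_e>0$. Hence $\sum_e\hat w_e\le\sqrt2\,p/c$ by (2.3), and by (2.2) the loss never exceeds $\sqrt2\,p/c+p$. The risk is thus at most $12pc+\sqrt2\,pc+pc^2\le15pc$.

(ii) Put
$$
L=1+\log(p^2/n),\quad y=\sqrt{n/L},\quad D=\lceil y/8\rceil,\quad b=\Big\lfloor\frac{p}{2D}\Big\rfloor,\quad\theta=\frac1{12y}.
$$
The assumptions give $1\le L\le3n$, so $3^{-1/2}\le y\le p$. It follows that $D\le\min\{2y,p/4\}$, that $\theta D\le1/6$, and that $b\ge\max\{2,p/(4D)\}$. In particular $p/\sqrt n\le8b$, whence $L\le1+2\log(8b)\le10\log b$.

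Take $D$ left blocks and $D$ right blocks of spins, all disjoint and of size $b$. Join each left block to each right block by an independent, uniformly random perfect matching. Let $W_e=\theta$ on the resulting $k=D^2b$ edges, and $W_e=0$ elsewhere. Then
$$
H(W)=D^2\log(b!)\ge\tfrac12k\log b.
$$

A pair lies in the span of a set of edges exactly when its ends are connected by them. There are at most $D^{m-1}$ paths of length $m$ between two given spins, and $\sum_{m\ge2}D^{m-1}\theta^m\le\theta/5$. Since $1-e^{-\theta}\le\theta$ and $\tanh(\theta/2)\ge0.45\theta$, Lemma A.1 gives
$$
0.45\,\theta\le\rho_e\le1.2\,\theta\ \text{ on edges},\qquad\rho_e\le0.2\,\theta\ \text{ on other pairs}.
$$
By Lemma A.6, $I_n\le0.6nk\theta^2=kL/240\le0.1k\log b$.

Now let $N=\lceil1024\,\theta^{-2}\log b\rceil$. For each left spin and each right block, guess that its partner in the block is the spin with which it has the largest empirical product moment. By Hoeffding's inequality, the guess is wrong with probability at most
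$$
b\exp(-N\theta^2/128)\le b^{-7}\le2^{-7}.
$$
By Fano's inequality, each partner has conditional entropy at most $0.1\log b$ given the $N$ observations. The $k$ partners determine $W$, so $I_N\ge0.4k\log b$.

Lemma A.6 and the bound $k\ge pD/4\ge py/32$ now yield
$$
R_n(\mathcal E)\ge\frac{0.3k\log b}{N}\ge\frac{k\theta^2}{C}\ge\frac{p}{Cy}.
$$

(iii) The assumptions force $p\ge40$. Put
$$
\theta=\tfrac14\sqrt{p/n},\qquad k=\Big\lfloor\frac{p}{8\theta}\Big\rfloor,\qquad b=\Big\lfloor\frac{2^p-1}{k}\Big\rfloor.
$$
Then $\theta\le1/4$ and $p/(16\theta)\le k\le n/2$. Hence $b\ge2^{7p/8}$ and $\log b\ge0.6p$. Since $k\theta\le p/8$ and $1/\theta\le2^{p/16}$, we also have
$$
10e^{k\theta}/\theta\le10e^{0.17p}\le\sqrt b. \tag{B.2}
$$

Fix $k$ disjoint groups of $b$ nonempty subsets. Choose $S_j$ uniformly from the $j$th group, independently over $j$. Let $W$ equal $\theta$ on $S_1,\dots,S_k$ and zero elsewhere, so that $H(W)=k\log b$. For every value of $W$,
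$$
E|\operatorname{span}A^+|\le E\,2^{|A^+|}\le(1+\theta)^k\le e^{k\theta}.
$$
Lemma A.1 therefore gives $\sum_S\rho_S\le e^{k\theta}$.

If $S_j\in\operatorname{span}A^+$, then either $S_j\in A^+$ or $S_j\in\operatorname{span}(A^+\setminus\{S_j\})$. The latter span depends only on the other groups, so it is independent of $S_j$. Averaging over $W$ and using (B.2), we get
$$
E\rho_{S_j}\le\theta+e^{k\theta}/b\le1.1\,\theta.
$$
By Lemma A.6, $I_n\le0.55nk\theta^2\le0.1k\log b$.

Let $N=\lceil200p/\theta^2\rceil$, and let $\hat\rho_S$ be the average of $\chi_S$ over $N$ observations. By Hoeffding's inequality and a union bound, the event
$$
\mathcal G=\big\{|\hat\rho_S-\rho_S|\le0.15\,\theta\text{ for all }S\big\}
$$
has probability at least $1-2^{p+1}e^{-2.25p}\ge0.99$. On $\mathcal G$, the list of nonempty sets with $\hat\rho_S\ge\theta/4$ contains every $S_j$, because $\rho_{S_j}\ge0.45\theta$. Every member of the list has $\rho_S\ge\theta/10$, so by (B.2) the list has at most $\sqrt b$ members. Conditioning on whether $\mathcal G$ occurs gives
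$$
H(W\mid X_1,\dots,X_N)\le\log2+\tfrac12k\log b+0.01k\log b\le0.6k\log b.
$$
Thus $I_N\ge0.4k\log b$, and Lemma A.6 yields
$$
R_n(\mathcal E)\ge\frac{0.3k\log b}{N}\ge\frac{k\theta^2}{C}\ge\frac{p^{3/2}}{C\sqrt n}.\qquad∎
$$

**Proof of Theorem 3.4.** Put $c=\sqrt{\ell/n}$. Lemma A.4, whose proof is valid for every $c>0$, shows that (2.5) holds for $Q=P$ with probability at least $1-\delta$. Suppose that it holds and that every $\hat\pi_e$ is positive. Then $\hat\pi_e\ge1/n$, and so
$$
\pi_e(P)-\hat\pi_e\le2c\sqrt{\hat\pi_e}+c^2\le(2c+c^2\sqrt n)\sqrt{\hat\pi_e}.
$$
By (A.1) and (2.3), $\sum_e\check w_e\sqrt{\hat\pi_e}\le\sqrt2\,p$. Using (2.2), the monotonicity of $G$ and Lemma A.3,
$$
\begin{aligned}
\mathrm{KL}(P\|P_{\check w})+H(P)&=G(\hat\pi)+\langle\check w,\pi(P)-\hat\pi\rangle\\
&\le G(\pi(P))+2\sqrt2\,pc+\sqrt2\,p\,(2c+c^2\sqrt n).
\end{aligned}
$$
The result follows from (A.2). ∎
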